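\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\A}{\mathbb A}\newcommand{\mf}{\mathfrak}\newcommand{\wt}{\widetilde}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\U}{\mathrm U}\newcommand{\As}{\mathrm{As}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Res}{\operatorname{Res}}
\newcommand{\vol}{\operatorname{vol}}\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Degenerate Whittaker periods]{Degenerate Whittaker periods on unitary groups: arbitrary Arthur parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mao, Wan and Zhang conjectured a formula for the degenerate Whittaker period of a non-tempered automorphic form, and Gan and Wang treated parameters of hook type by theta correspondence. We prove the formula on all unitary groups over number fields, for every cuspidal representation with non-zero period and with no restriction on its Arthur parameter.
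\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The last section of Gan--Wang \cite{GW} evaluates the degenerate Whittaker period of a cusp form whose Arthur $\mathrm{SL}_2$ is of hook type. Our aim is to solve the same problem on unitary groups for all Arthur parameters.

\subsection{Background}
Relative Langlands duality \cite{BZSV} predicts the periods of automorphic forms in terms of $L$-values. The basic tempered case is the Lapid--Mao conjecture \cite{LM1} for the Whittaker period. For a non-tempered parameter, Mao, Wan and Zhang \cite[\S1.2]{MWZ} use instead the period $\mathcal P$ attached to the Barbasch--Vogan dual of the Arthur nilpotent orbit. Write $\mf g^\vee=\bigoplus\rho_j\otimes\mathrm{Sym}^j$ under the Arthur $\mathrm{SL}_2$. In type $A$, their conjecture is that
\begin{equation}\label{MWZ}
|\mathcal P(\varphi)|^2/\|\varphi\|^2=\prod_jL(1+j/2,\rho_j)^{-1},
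\end{equation}
up to zeta values, the order of a component group, and finitely many local factors, whose definition they leave open. They state it for split groups, but \eqref{MWZ} makes equal sense for unitary groups. This conjecture is what turns their comparisons of relative trace formulas into the period formulas of \cite{BZSV}.

\subsection{Earlier results}
For generic parameters of unitary groups, \eqref{MWZ} is due to Beuzart-Plessis--Chaudouard \cite{BPC} and Morimoto \cite{Mo}. See \cite{LMM} for symplectic and even orthogonal groups. Gan and Wang deduce the hook case on $\mathrm O_{2k}$ from the generic case, with local factors defined through the theta correspondence. A theta lift adds to the parameter a block $\tau\boxtimes S_b$ in which $\tau$ is a character, so that method does not reach non-tempered blocks of higher rank.

\subsection{Main result}
Let $E/k$ be a quadratic extension of number fields with character $\eta$, and let $G=\U(V)$ with $\dim V=N$. Let $\pi$ be an irreducible cuspidal representation of $G(\A)$, with parameter
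\[ \Psi=\tau_1\boxtimes S_{b_1}\boxplus\cdots\boxplus\tau_r\boxtimes S_{b_r},\qquad b_1\le\cdots\le b_r. \]
Here $\tau_i$ is a conjugate self-dual cuspidal representation of $\GL_{n_i}(\A_E)$, the pairs $(\tau_i,b_i)$ are distinct, and $L(s,\tau_i,\As^{(-1)^{N+b_i}})$ has a pole at $s=1$. The dual orbit has partition $[d_1,\dots,d_{b_r}]$, where $d_j=\sum_{b_i\ge j}n_i$. A rational form of this orbit gives a period $\mathcal P$, defined in \S\ref{descent}. It is scalar-valued if all $d_j$ are odd, and takes values in a product of Weil representations in general.

By the Clebsch--Gordan rule, $\prod_jL(1+j/2,\rho_j)$ equals
\[ \mathbf L(\Psi)=\prod_i\prod_{m=0}^{b_i-1}\Big(L\big(b_i-m,\tau_i,\As^{(-1)^{N+m}}\big)\prod_{j>i}L\big(\tfrac{b_i+b_j}2-m,\tau_i\times\tau_j^\vee\big)\Big). \]
Put $\Delta_G=\prod_{j=1}^NL(j,\eta^j)$. We use Tamagawa measures.

\begin{thm}\label{main}
Suppose that $\mathcal P$ is non-zero on $\pi$. For every sufficiently large finite set $S$ of places and every non-zero $\varphi=\otimes\varphi_v\in\pi$ spherical outside $S$,
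\[ \frac{\|\mathcal P(\varphi)\|^2}{\|\varphi\|^2}=\frac1{2^r}\cdot\frac{\Delta_G^S}{\mathbf L^S(\Psi)}\prod_{v\in S}\frac{\|l_v(\varphi_v)\|^2}{\|\varphi_v\|^2}. \]
\end{thm}

The functionals $l_v$ are normalised in \S\ref{global} by comparing a local zeta integral with a local intertwining integral. Apart from the fixed choices of \S\ref{prelim}, this normalisation involves only the components at $v$ of the $\tau_i$, of $\pi$ and of its successive descents. We assume neither the Ramanujan conjecture nor any local condition on $\pi$.

Theorem \ref{main} is obtained by removing one column of the partition at a time. Let $D$ be the Bessel or Fourier--Jacobi descent of corank $d=d_1$ from $G$ to $H=\U(W)$, with Weil representation $\omega$ and twisting character $\lambda$ as in \S\ref{descent}. Put
\[ \Psi^\pm=\boxplus_i\,\tau_i\boxtimes S_{b_i\pm1},\qquad r_1=\#\{i:b_i=1\}, \]
and let $\mathbf L_0(\Psi)$ be the product of the factors with $m=0$ in $\mathbf L(\Psi)$.

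\begin{thm}\label{step}
If $D\pi\ne0$, then $D$ maps $\pi$ to $\omega\otimes\sigma$ for an irreducible cuspidal representation $\sigma$ of $H(\A)$ with parameter $\Psi^-\lambda$. For $S$ and $\varphi$ as above,
\[ \frac{\|D\varphi\|^2}{\|\varphi\|^2}=\frac{\Delta_G^S}{2^{r_1}\Delta_H^S\,\mathbf L_0^S(\Psi)}\prod_{v\in S}\frac{\|B_v^\natural\varphi_v\|^2}{\|\varphi_v\|^2}, \]
where $B_v^\natural:\pi_v\to\omega_v\otimes\sigma_v$ is the normalised local functional.
\end{thm}

\subsection{Method of proof}
We follow the plan of Lapid--Mao \cite{LM2}, who obtain the norm of a generic cusp form from the automorphic descent of Ginzburg--Rallis--Soudry \cite{GRS}. Our Eisenstein series is induced from the $\tau_i$ and $\sigma$, as in the twisted descent of Jiang--Zhang \cite{JZ}. It produces a square-integrable function with parameter $\Psi^+\lambda$. One descent of this function contains $\pi$, and two descents give its constant term.

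The point $s_i=b_i/2$ may lie on more than $r$ singular hyperplanes, and $L$-values occurring there may vanish. We therefore take no residue of the Eisenstein series itself. We take a spectral projection of a wave packet, and compute its periods as atoms of spectral measures. Placing the $b_i$ in increasing order makes all $L$-values to the left of $1$ cancel, and the finiteness of the measures controls the local poles.

\subsection{Local relative characters}
Suppose all $d_j$ are odd. At split finite places outside a finite set independent of $\pi$, we show in \S\ref{local} that $|l_v|^2$ is the stable integral of a matrix coefficient, as in \cite{LM1}. We do not prove such a description in the remaining cases, so for generic parameters \cite{Mo} is more precise locally. Nor do we determine which members of a packet have non-zero period.

\section{Preliminaries}\label{prelim}

Fix a non-trivial character $\psi$ of $k\backslash\A$, and write $[G]=G(k)\backslash G(\A)$.

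\subsection{The periods under consideration}\label{descent}
A \emph{chain} of length $d$ is a Hermitian space $C$ with a basis $c_i$, where $i=-\frac{d-1}2,\dots,\frac{d-1}2$, such that $\langle c_i,c_m\rangle=0$ for $i+m\ne0$ and the nilpotent map $e:c_i\mapsto c_{i-1}$ is skew-adjoint.

Let $V=C\perp W$. Give $c_i$ degree $i$ and $W$ degree $0$, and put $eW=0$. This grades $\mf g=\mf u(V)$. Set
\[ H=\U(W),\quad U=\exp\mf g_{>0},\quad U^1=\exp\mf g_{\ge1},\quad\chi(\exp x)=\psi(\tr ex). \]
If $d$ is odd, then $U=U^1$, and we put $\lambda=1$ and $\omega=\chi$. If $d$ is even, fix a Hecke character $\lambda$ of $E$ extending $\eta$. Let $\omega$ be the Weil representation of $UH$ with splitting character $\lambda^{-1}$ on which $U^1$ acts by $\chi$.

In both cases $\omega$ is realised by theta series $\theta_\phi$, with the norm of $L^2([U])$. Put
\[ D\varphi(x)=\int_{[U^1]}\varphi(ux)\chi(u)^{-1}du,\qquad x\in[UH]. \]
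We regard $D\varphi$ as an element of $\omega\otimes L^2([H])$. Its \emph{components} are the functions $\varphi_\phi(h)=\int_{[U]}\varphi(uh)\overline{\theta_\phi(uh)}\,du$.

A rational form of the dual orbit is given by a decomposition of $V$ into chains of lengths $d_1,\dots,d_{b_r}$. The period $\mathcal P$ is the composite of the corresponding descents, in this order. This is the iterated form of the Fourier coefficient. One passes to the form attached to an $\mf{sl}_2$-triple by root exchange, which changes only the local factors; for odd $d_j$ this is Step 1 of \S\ref{two}.

\subsection{Notation}
Let $C^-$ be $C$ with its form negated, and put $\wt V=C^-\perp V$ and $\wt G=\U(\wt V)$. Apply \S\ref{descent} to this decomposition, with $\lambda^{-1}$ in place of $\lambda$, to obtain $\wt U$, $\wt U^1$ and $\wt\omega$. Put $J=\wt UG$ and $\tilde e=e^-+e$. From now on $\chi(\exp x)=\psi(\tr\tilde ex)$, which agrees with both earlier characters.

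Give $c_i^-$ bidegree $(i,0)$ and the graded piece $V_m$ bidegree $(0,m)$. Let $\wt{\mf g}_j$ be the part of total degree $j$. Let $[i,m]\subset\wt{\mf g}$ be the space of $x-x^*$ with $x:V_{-m}\to Ec_i^-$.

The subspaces $X=\{c+c^-\}$ and $X'=\{c-c^-\}$, with $c\in C$, are isotropic, graded and $\tilde e$-stable. Let $P$ be the stabiliser of $X$, with Levi factor $\GL_d\times H$. Let $N'$ be the unipotent radical of the stabiliser of $X'$, and $Z\subset\GL_d$ the upper unitriangular group, which raises degrees. Put $\mf l=\wt{\mf g}_{1/2}\cap\mf p$ and
\[ \mf r=\wt{\mf u}^1+\mf u^1+\mf l+\sum_{m>0}[\tfrac12,m],\qquad R=\exp\mf r\subset J. \]
The last two summands are zero for odd $d$.

Let $l=\lfloor d/2\rfloor$, and let $F$ be spanned by the $c_i^-$ with $i>0$. By Witt's theorem, the $J$-orbit of $X$ over any field consists of the isotropic $d$-planes whose intersection with $F^\perp$ has dimension $d-l$ and, for odd $d$, is not orthogonal to $c_0^-$. In particular $PJ$ is open. Computing the stabiliser gives the following.
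\begin{itemize}
\item $J\cap P$ acts on $X$ through $Z\cdot\GL_l$, and the preimage of $Z$ is $(R\cap P)H$.
\item $\wt U^1\cap P$ maps onto the unipotent radical $Z'$ of type $(l+1,1,\dots,1)$.
\item $R=\wt U^1(R\cap P)$.
\end{itemize}

When $\chi$ is a character of a unipotent group $\exp\mf n$, write
\[ \mathcal F_{\mf n}\Phi(g)=\int_{[\exp\mf n]}\Phi(ng)\chi(n)^{-1}dn. \]
For $\phi\in\wt\omega$ and $\varphi\in\pi$ we have, as functions on $[H]$,
\begin{equation}\label{contract}
\mathcal F_{\mf r}(\theta_\phi\varphi)=(\phi(0),D\varphi).
\end{equation}
For odd $d$ the right side is simply $D\varphi$. For even $d$, integrating over $\sum_{m>0}[\frac12,m]$ evaluates $\phi$ at $0$ in the mixed model, giving a vector of $\omega^\vee$. Integrating over $\mf l$ then contracts $\omega^\vee$ with $\omega$.

\subsection{Measures}
Local measures come from rational gauge forms. The set $S$ contains the Archimedean places, some finite place, and every place where any datum is ramified. Outside $S$ we give integral points volume $1$, which puts a factor $(\Delta_G^S)^{-1}$ in the Tamagawa measure of $G$.

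\subsection{Results used}\label{facts}
We use the following known results.

(A) Every irreducible discrete representation of a unitary group has multiplicity one and has a parameter $\Psi$. The parameter determines the infinitesimal character, the unramified components, and the components $\pi(\Psi_v)$ at split places. For quasi-split groups see \cite{Mok,Moe,MR}. The general case follows by theta lifting in the stable range \cite{Li,CZ}. We take the endoscopic classification as given.

(B) Local Bessel and Fourier--Jacobi functionals between irreducible representations are unique up to scalars \cite{AGRS,Su,GGP,SZ,JSZ,LS}.

(C) The function $L^S(s,\tau_i\times\tau_j^\vee)$ is entire, apart from a simple pole at $1$ when $\tau_i\cong\tau_j$. The functions $L^S(s,\tau_i,\As^\pm)$ are holomorphic for $\Re s>0$, $s\ne1$, and their product is $L^S(s,\tau_i\times\tau_i^\vee)$. All of these have finite order and no zeros in $\Re s\ge1$. The Rankin--Selberg products converge absolutely for $\Re s>1$, and the local exponents of $\tau_i$ lie in $(-\frac12,\frac12)$. See \cite{JS,MW2,GS,GL}.

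(D) Isobaric representations $\Pi,\Pi'$ over $E$ which agree at almost all split places are equal \cite{Ra}. We need this for non-unitary summands too, so here is a proof. Cancel common summands, and let $\tau|\cdot|^x$ be a remaining one, with $\tau$ unitary and $x$ minimal. If $\nu$ is trivial on $\A^\times$ and unramified outside $S$, then
\[ L^S(s,\Pi\times\tau^\vee\nu)/L^S(s,\Pi'\times\tau^\vee\nu) \]
is independent of $\nu$. At $s=1-x$ it has a zero or pole for $\nu=1$, and neither for all but finitely many $\nu$. Enlarging $S$ to admit such a $\nu$ gives a contradiction.

\section{Square-integrability of descents}

\begin{lem}\label{split}
At a split finite place, $(\pi(\Psi_v)\otimes\omega_v^\vee)_{U_v}\cong\pi(\Psi_v^-\lambda_v)$.
\end{lem}

\begin{proof}
Here $G_v=\GL_N(k_v)$. Lower the degree of $W$ continuously from $0$ to $-\frac{d-1}2$, and follow the subalgebra $\mf g_{>1/2}$. It changes when $W$ has degree $i-\frac12$, and then $\mathrm{Hom}(c_{i-1},W)$ is replaced by $\mathrm{Hom}(W,c_i)$. These spaces are in perfect duality under $\tr e[\,,\,]$. By local root exchange \cite{GGS}, the $\chi$-coinvariants change only by a power of $|\det|$. For even $d$, tensoring with $\omega_v^\vee$ amounts to taking coinvariants for a Lagrangian in $\mf g_{1/2}$ and twisting by $\lambda_v|\det|^{\pm1/2}$.

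At the end we have the unipotent radical of type $(1^{d-1},N-d+1)$. Its coinvariants are filtered by the derivatives of order at least $d$ \cite{BZ}. The highest derivative of $\pi(\Psi_v)$ has order $d$ and is a twist of $\pi(\Psi_v^-)$ by $|\det|^{-1/2}$ \cite{Ze,Ta}. So the lemma holds up to $|\det|^x$, where $x$ depends only on $N$ and $d$. Using the other place of $E$ above $v$ changes the sign of $x$, so $x=0$.
\end{proof}

\begin{prop}\label{L2}
Let $\Phi$ be a smooth $K$-finite function of uniform moderate growth on $[G]$, spherical outside $S$. Suppose that it generates $\pi(\Psi_v)$ at every split $v\notin S$. Then $\Phi$ is a square-integrable automorphic form with parameter $\Psi$.
\end{prop}

\begin{proof}
We first show that $\Phi$ is automorphic. Pair a constant term of $\Phi$ with a vector induced from an irreducible cuspidal representation of the Levi factor $M$. This gives a function $c$ on $\mf a_M$.

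At a split $v\notin S$, the Hecke algebra acts on $c$ through translations by a rational lattice scaled by $\log q_v$. The group algebra of that lattice is generated by at most $N!$ elements over the Hecke algebra. Two places of different residue characteristic give a dense group of translations. Hence all translates of $c$ span a space of dimension at most $N!^2$, and $c$ is an exponential polynomial of bounded degree.

Each exponent gives a cuspidal datum with the Satake parameters of $\Psi$ at split places. By (A) and (D), it has the infinitesimal character of $\Psi$. So one ideal of finite codimension in the centre of the enveloping algebra kills all cuspidal components of $\Phi$. It therefore kills $\Phi$ \cite[I.3.7]{MW1}.

Now take the graded piece of Franke's filtration \cite[Theorem 14]{Fr} in which $\Phi$ has non-zero image. We obtain a non-zero equivariant map from the finite-adelic module generated by $\Phi$ to an induced representation
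\[ \delta_1|\cdot|^{x_1}\times\cdots\times\delta_p|\cdot|^{x_p}\rtimes\delta_0,\qquad x_1\ge\cdots\ge x_p\ge0, \]
with all $\delta_a$ unitary and discrete. It suffices to show that $p=0$ for every such map.

By \cite{MW2} and (A), the $\delta_a|\cdot|^{x_a}$, their conjugate duals and $\delta_0$ define a multisegment $\mf m$ of cuspidal automorphic representations. By (D), it has the same support as $\Psi$.

At a split $v\notin S$, the induced representation is a product of characters of general linear groups, with segments $\mf m_v$. By (C), the real centre of a later segment exceeds that of an earlier one by less than $1$. So no segment precedes a later one. By \cite[Theorem 6.1]{Ze}, the only irreducible subrepresentation is the one with Zelevinsky multisegment $\mf m_v$. Thus $\mf m_v$ is the multisegment of $\pi(\Psi_v)$, which has no linked pair.

It follows that $\mf m$ has no linked pair. Such a multisegment is determined by its support, so $\mf m=\Psi$. If $p>0$, then $\delta_1|\cdot|^{x_1}$ and its conjugate dual would be two equal blocks of $\Psi$, which is impossible.
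\end{proof}

Apply this on $H$ to the $K$-finite projections of the components $\varphi_\phi$, for $\varphi\in\pi$. They are automorphic and rapidly decreasing, hence cuspidal, and have parameter $\Psi^-\lambda$. From now on assume $D\pi\ne0$, and fix an irreducible $\sigma$ occurring in it. On vectors spherical outside $S$, (B) gives
\[ \mathrm{pr}_\sigma\circ D=\bigotimes_{v\in S}B_v,\qquad B_v:\pi_v\to\omega_v\otimes\sigma_v, \]
with respect to isometric factorisations. Following \eqref{contract}, define
\[ \beta_v:\wt\omega_v\otimes\pi_v\to\sigma_v,\qquad\beta_v(\phi\otimes\varphi)=(\phi(0),B_v\varphi). \]

\section{Two descents and the constant term}\label{two}

We use root exchange in the following form \cite[\S7.1]{GRS}. Let $\mf c\oplus\mf x\oplus\mf y$ be the Lie algebra of a unipotent group, with derived algebra in $\mf c$. Suppose that $\tr\tilde e[\,,\,]$ has $\mf c$ in its radical, vanishes on $\mf x\times\mf x$ and $\mf y\times\mf y$, and pairs $\mf x$ with $\mf y$ perfectly. Suppose also that $\chi$ is trivial on $\exp\mf y$. Then
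\begin{equation}\label{exchange}
\mathcal F_{\mf c+\mf y}\Phi(g)=\int_{\mf y(\A)}\mathcal F_{\mf c+\mf x}\Phi(e^yg)\,dy.
\end{equation}
For $\Phi$ of uniform moderate growth, the integrand is a Schwartz function of $y$. Translating $g$ by $\exp\mf x$ gives its Fourier transform, so the exchange is injective. If $\Phi$ is spherical outside $S$ and $g\in\wt G(k_S)$, the integral reduces to $\mf y(k_S)$.

\begin{prop}\label{DD}
There is a sequence of $H$-stable subspaces $\mf y_1,\dots,\mf y_n$ of $\wt{\mf g}$ with the following property. Let $\Phi$ have uniform moderate growth on $[\wt G]$ and be spherical outside $S$. Suppose that at some split $v\notin S$ it generates a representation induced from a character of a parabolic subgroup with $d$ blocks. Then, for $h\in H(\A)$ and $g\in\wt G(k_S)$,
\[ \mathcal F_{\mf r}\Phi(hg)=\int_{Y(k_S)}\mathcal F_{\mf z+\mf n'}\Phi(hyg)\,dy. \]
Here $y=e^{y_n}\cdots e^{y_1}$ with $y_a\in\mf y_a(k_S)$, and the integral is iterated, with $y_n$ innermost.
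\end{prop}

\begin{proof}
All subalgebras below are normalised by $H$, which preserves their measures, so $h$ may be moved to the left.

\emph{Step 1: from $\mf r$ to $\wt{\mf g}_{\ge1}+\mf l$.} For a set $\Lambda$ of pairs, put
\[ \mf r_\Lambda=\mf u(C^-)_{\ge1}+\mf g_{\ge1}+\sum_{(i,m)\in\Lambda}[i,m]. \]
The bracket of $[i,m]$ and $[i',m']$ has a component in $\mf u(C^-)_{i+i'}$ if $m+m'=0$, one in $\mf g_{m+m'}$ if $i+i'=0$, and no other. So $\mf r_\Lambda$ is a subalgebra on which $\chi$ is a character, provided that:
\begin{enumerate}
\item $\Lambda$ is closed under increasing either coordinate;
\item no sum of two elements of $\Lambda$ is $(c,0)$ or $(0,c)$ with $c\le1$.
\end{enumerate}
It is unipotent, being spanned by elements of non-zero bidegree.

Start with $\Lambda=\{i\ge1\}\cup\{i=\frac12,m>0\}$. Call a pair \emph{old} if $i\ge1$ and $i+m\le0$. Replace the old pairs $(i,m)$ by $(1-i,-m)$ one at a time, in increasing lexicographic order. This preserves (1) and ends with $\Lambda=\{i+m\ge1\}$.

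A failure of (2) must involve an old pair $(i,m)$ that is still present, since all other pairs have total degree at least $1$. If the other pair is $(i',-m)$ with $i'\le1-i$, then $(1-i,-m)$ is present by (1), which is false. Otherwise the other pair lies in row $-i$. That row is filled only after all old pairs of row $i$ have gone. So (2) always holds.

The spaces $[i,m]$ and $[1-i,-m]$ are in perfect duality. For even $d$, the space $\wt{\mf g}_{1/2}=[\frac12,0]+\mf g_{1/2}$ raises bidegrees and normalises each of these $\mf r_\Lambda$ together with its character. So its Lagrangian $\mf l$ may be added throughout. Each replacement is now an instance of \eqref{exchange}.

\emph{Step 2: from $\wt{\mf g}_{\ge1}+\mf l$ to $\mf z+\mf n'$.} We deform the grading, as in \cite{GGS}. Give $X,W,X'$ the weights $-1,0,1$. To an element of total degree $j$ and weight $w$, assign $t$-degree $j+tw$. Then $\tilde e$ has $t$-degree $-1$. The subalgebra of $t$-degree $>\frac12$ is $\wt{\mf g}_{\ge1}+\mf l$ for small $t<0$, and $\mf z+\mf n'$ for large $t$.

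At a value $t\ge0$ where this subalgebra jumps, call it $\mf c$. Write the part of $t$-degree $\frac12$ as $\mf x+\mf y$, with $w>0$ on $\mf x$ and $w<0$ on $\mf y$. We must pass from $\mf c+\mf y$ to $\mf c+\mf x$. On $\mf y$ we have $j>0$, so $\mathrm{ad}\,\tilde e$ is injective there. Hence $\mf y$ is dual to $\mf x/\mf x^e$, where $\mf x^e$ is the centraliser of $\tilde e$ in $\mf x$. To apply \eqref{exchange} with $\mf c+\mf x^e$, it remains to show that $\mathcal F_{\mf c+\mf y}\Phi$ has no non-constant Fourier term along $\mf x^e$.

Such a term gives a functional on the induced representation at $v$, equivariant for a character $\chi'$ of $\exp(\mf c+\mf y+\mf x^e)$. By Bruhat theory, $\chi'$ is trivial on the stabiliser of some point of the flag variety. Thus $\chi'=\psi_v(\tr(u\log\cdot))$ for some $u$ in the nilradical of a parabolic subgroup with $d$ blocks. In particular $u^d=0$.

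Since $\chi'=\chi$ on $\exp\mf c$, we have $u=\tilde e+u_0+\cdots$, where $u_0$ has $t$-degree $-\frac12$ and the omitted terms have higher $t$-degree. The part of $u^d=0$ in $t$-degree $\frac12-d$ is
\[ \sum_{a=0}^{d-1}\tilde e^{\,a}u_0\tilde e^{\,d-1-a}=0. \]
On $X$ and on $X'$, the identity equals $\sum_a\tilde e^{\,d-1-a}z\tilde e^{\,a}$, where $z$ sends the lowest basis vector to the highest and kills the rest. Every $x\in\mf x^e$ is a sum of maps commuting with $\tilde e$ which have source $X$ or target $X'$. So $x$ too has the form $\sum_a\tilde e^{\,d-1-a}z'\tilde e^{\,a}$. It follows that $\tr(ux)=\tr(u_0x)=0$, so $\chi'$ is trivial on $\exp\mf x^e$.
\end{proof}

\section{Periods of Eisenstein series}

Let $Q\subset P$ be the standard parabolic subgroup with Levi factor $\prod\GL_{n_i}\times H$. Put
\[ I(s)=\tau_1\lambda|\cdot|^{s_1}\times\cdots\times\tau_r\lambda|\cdot|^{s_r}\rtimes\sigma,\qquad s_i^\circ=b_i/2. \]
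Then $I(s^\circ)$ has the Satake parameters of $\Psi^+\lambda$.

A \emph{family} is an entire section of $I_v(s)$ of finite order in vertical strips, and of fixed level if $v$ is finite. Applying the Jacquet integral of $\GL_d$ to a family $f$ gives a function $W_f:\wt G_v\to\sigma_v$, again entire of finite order \cite[\S2]{BP}. Global families $f=\otimes f_v$ will be the standard spherical ones outside $S$, and $E(f,s)$ denotes the Eisenstein series. Write
\[ \epsilon=(-1)^{N+1},\quad L_{ij}(s)=L^S(s,\tau_i\times\tau_j^\vee)=L_{ji}(s),\quad L_i(s)=L^S(s,\tau_i,\As^\epsilon). \]

\subsection{Test sections}
For $\xi\in\wt\omega_v\otimes\pi_v$, consider
\[ \mathcal Z_v(f,\xi)=\int_{((R\cap P)H)_v\backslash J_v}\langle W_f(j),\beta_v(j\xi)\rangle\,dj. \]
Call $f$ \emph{elementary} if it is supported in $P_vJ_v$ and $W_f|_{J_v}=a(s)W^0$, where $a(s^\circ)=1$, and $W^0$ is independent of $s$ and compactly supported modulo $(R\cap P)H$. Call $f$ \emph{good} if it is elementary, or is the convolution of an elementary family with a Schwartz function on $J_v$. For good $f$,
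\[ \mathcal Z_v(f,\xi)=a(s)\langle\xi_f,\xi\rangle \]
for a smooth vector $\xi_f\in\wt\omega_v\otimes\pi_v$. The map $f\mapsto\xi_f$ commutes with convolution.

\begin{lem}\label{test}
There is an elementary $f$ with $\xi_f\ne0$.
\end{lem}

\begin{proof}
For $i\le l$, let $N_i\cong E_v^i$ be the $(i+1)$-st column group of $Z$. Let $Y_i\subset\GL_i$ consist of the matrices which differ from $1$ only in the last row $e_iy$. Put $\psi_E=\psi\circ\mathrm{Tr}_{E/k}$. For $\alpha_i\in C_c^\infty(Y_i)$ and a vector $u$ in the inducing representation of $\GL_d$, set
\[ \mathcal K_iu=\int_{N_i}n\cdot\Big(\int_{Y_i}\alpha_i(y)\psi_E(-e_iyn)\,y^{-1}u\,dy\Big)dn, \]
where $dy$ is additive measure on the last row. The inner integral decreases rapidly in $n$.

Take a flat section $u_0$ with $W_{u_0}(1)=1$ at $s^\circ$, and let $u=\mathcal K_l\cdots\mathcal K_1u_0$. By Fourier inversion, the restriction of $W_u$ to $\GL_l$ is given by
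\[ W_u(zy_1\cdots y_l)=\chi(z)\prod\alpha_i(y_i)\cdot W_{u_0}(1), \]
and is zero elsewhere. Extend $u\otimes w$, with $w\in\sigma_v$, to a section by a bump function on a transversal to $P_v$ inside $J_v$. This family is elementary. If all bump functions are non-negative and have small support, then $\mathcal Z_v(f,\xi)\ne0$ at $s^\circ$ for a given $\xi$ with $\langle w,\beta_v\xi\rangle\ne0$.
\end{proof}

\subsection{Unramified computation}

\begin{lem}\label{unram}
Let $v\notin S$ and $\tau=\times_i\tau_{i,v}|\cdot|^{s_i}$, with all $\Re s_i$ large. Take spherical data for which $W_f(1)=\beta_v(\xi)$ is a unit vector. Then, in terms of local factors,
\[ \mathcal Z_v(f,\xi)=\frac{L(\frac12,\tau\times\Psi^\vee)}{L(1,\tau\times(\Psi^-)^\vee)\,L(1,\tau,\As^\epsilon)}. \]
\end{lem}

\begin{proof}
For odd $d$ this is the unramified identity of \cite[\S4]{JZ}.

Let $d=2l$. We use Boisseau's computation \cite[\S7]{Bo}. Take a Fourier--Jacobi functional $\pi_1\to\omega_\mu\otimes\pi_2$ of corank $2l$ between unramified representations, in dimensions congruent to $N$ modulo $2$, where $\mu$ is the splitting character. Let $b(m)$ be its spherical function on $\GL_l$, and $\delta$ the modulus of the corresponding maximal parabolic subgroup. Then for unramified $\rho$, with normalised Whittaker function $W_\rho$,
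\begin{equation}\label{Bo}
\int_{Z_l\backslash\GL_l}W_\rho(m)b(m)\delta(m)^{-\frac12}|\det m|^{\frac12}dm=\frac{b(1)\,L(\frac12,\rho\times\pi_1)}{L(1,\rho\times\pi_2\mu)L(1,\rho,\As^\epsilon)}.
\end{equation}

Both sides of the lemma are analytic in the Satake parameters of $\tau$. So we may take $\tau=\rho_1\times\rho_2$, with both factors of rank $l$, in general position, and with $\rho_1$ much more positive than $\rho_2$. Write $*$ for the conjugate dual. Put $\pi'=\rho_2\lambda\rtimes\sigma_v$ and $\Psi'=\rho_2\boxplus\rho_2^*\boxplus\Psi^-$.

Insert the Jacquet integral of $\rho_1\times\rho_2$ into $\mathcal Z_v$. For the standard spherical section this gives $W_f(1)$ the factor $L(1,\rho_1\times\rho_2^\vee)^{-1}$. The Jacquet integral runs over the complements of $X\cap F^\perp$ in $X$. It combines with the integral over $(\wt U\cap P)\backslash\wt U$ into an integral over the unipotent radical $N_F$ of the stabiliser of $F$. After an integral translation, $\mathcal Z_v$ is therefore the map
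\[ \rho_1\lambda\rtimes\pi'\longrightarrow\wt\omega\otimes\pi,\qquad f\longmapsto\int_{N_F}\wt\omega(n)^{-1}(W_{\rho_1}\otimes\mathcal Z_0)(f(n))\,dn. \]
Here we induce from the parabolic subgroup opposite to the stabiliser of $F$, and $\mathcal Z_0:\pi'\to\wt\omega\otimes\pi$ is the remaining integral over $G$. By the Iwasawa decomposition and \eqref{Bo} for $(\pi^\vee,\sigma^\vee)$, the spherical value $z_0$ of $\mathcal Z_0$ is the formula of the lemma with $\rho_2$ in place of $\tau$.

Let $b$ be the spherical function of the displayed map. Let $z$ be the scalar $\varpi^n$ in $\GL(F)$, and $\zeta$ the central character of $\rho_1^*\lambda$. We compute the limit of $b(z)/(\delta^{1/2}\zeta)(z)$ as $n\to\infty$ in two ways.

Conjugating the variable of integration by $z$, dominated convergence and the Gindikin--Karpelevich formula give
\[ z_0\cdot\frac{L(0,\rho_1\times\Psi'^\vee)L(0,\rho_1,\As^\epsilon)}{L(1,\rho_1\times\Psi'^\vee)L(1,\rho_1,\As^\epsilon)}. \]
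Next apply \eqref{Bo} to $b$, with $\rho\lambda^{-1}$ in place of $\rho$. The right side is $b(1)L(\frac12,\rho\times\rho_1^*)\,\mathcal Q(\rho)$, where
\[ \mathcal Q(\rho)=\frac{L(\frac12,\rho\times(\rho_1\boxplus\Psi'))}{L(1,\rho\times\Psi)L(1,\rho,\As^{-\epsilon})}. \]
For Schur functions in $l$ variables, the coefficient of $\det(x)^n$ in $s_\nu(x)\prod(1-x_iy_j)^{-1}$ is $\det(y)^ns_\nu(y^{-1})$ if $\nu\subset(n^l)$, and zero otherwise. Hence the limit is also
\[ b(1)\,\mathcal Q\big((\rho_1^*)^\vee|\cdot|^{-\frac12}\big)=b(1)\frac{L(0,\rho_1\times\Psi'^\vee)L(0,\rho_1,\As^\epsilon)}{L(\frac12,\rho_1\times\Psi^\vee)}. \]
Solve for $b(1)$ and multiply by $L(1,\rho_1\times\rho_2^\vee)$. This gives the lemma.
\end{proof}

\subsection{Inner product}

\begin{prop}\label{RS}
Let $f_v$ be good for all $v\in S$, and let $\xi\in\wt\omega\otimes\pi$ be factorisable and spherical outside $S$. Then
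\[ \int_{[J]}E(f,s)(j)\overline{\xi(j)}\,dj=\frac{\Delta_H^S}{\Delta_G^S}\,z(s)\prod_{v\in S}\mathcal Z_v(f_v,\xi_v), \]
where
\[ z(s)=\frac{\prod_{i,j}L_{ij}(1+s_i-s_j^\circ)}{\prod_iL_i(1+2s_i)\prod_{i<j}L_{ij}(1+s_i-s_j)L_{ij}(1+s_i+s_j)}. \]
\end{prop}

\begin{proof}
We may take the $f_v$ elementary and $s$ generic and far into the positive cone. The usual gauge estimates then justify the unfolding. By the support condition, only the open orbit contributes. We obtain an integral over $(J\cap P)(k)\backslash J(\A)$ of $\bar\xi$ against an Eisenstein series on $\GL_d$ with values in $\sigma$.

Since $\xi$ is $\wt U^1$-equivariant, we may replace that series by its $\chi$-coefficient along $Z'$. Take the Fourier expansion of this coefficient on the mirabolic subgroup of $\GL_{l+1}$. At a finite place of $S$, the Whittaker function is compactly supported on $Z_l\backslash\GL_l$. So the vector lies in the bottom piece of the Bernstein--Zelevinsky filtration of the $(Z',\chi)$-coinvariants, and all degenerate terms vanish. The coefficient is therefore the sum of the translates of $W_f$ over $Z_l\backslash\GL_l(E)$.

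Unfold this sum and integrate over $[(R\cap P)H]$. As $R=\wt U^1(R\cap P)$, this replaces $\xi$ by the projection of $\mathcal F_{\mf r}\xi$ to $\sigma$. By \eqref{contract}, we get the product of the $\mathcal Z_v$.

Outside $S$, the Jacquet integral contributes $\prod_{i<j}L_{ij}(1+s_i-s_j)^{-1}$. In Lemma \ref{unram}, the factors from $\tau_i$ and the $j$-th blocks of $\Psi$ and $\Psi^-$ telescope to $L_{ij}(1+s_i-s_j^\circ)$.
\end{proof}

\subsection{Constant term}
Let $f$ be any family and $g\in\wt G(k_S)$. Langlands' formula for the constant term has one summand for each set $A\subset\{1,\dots,r\}$ of blocks whose sign is changed. As functions on $[H]$,
\begin{equation}\label{CT}
\mathcal F_{\mf z+\mf n'}E(f,s)(\,\cdot\,g)=\sum_Am_A(s)\bigotimes_{v\in S}M_{A,v}f_v(g_v).
\end{equation}
Here $M_{A,v}$ is an intertwining operator followed by a Jacquet integral. Its rank-one factors have arguments $s_i$ for $i\in A$, then $s_i+s_j$ for $i<j$ in $A$, and $s_i-s_j$ for $i<j$ with $i\in A$, $j\notin A$. The Gindikin--Karpelevich and Casselman--Shalika formulas give
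\[ m_A(s)=\prod_{i\in A}\Big(\frac{L_i(2s_i)}{L_i(1+2s_i)}\prod_{j:\,b_j>1}\frac{L_{ij}(1+s_i-s_j^\circ)}{L_{ij}(s_i+s_j^\circ)}\Big)\prod_{i<j}m_{ij}. \]
With $L^\pm=L_{ij}(1+s_i\pm s_j)$, the factor $m_{ij}$ is given by the table
\[ \begin{array}{c|cc} & j\notin A& j\in A\\\hline i\notin A&1/L^-&1/L^+\\ i\in A&L_{ij}(s_i-s_j)/L^+L^-&L_{ij}(s_i+s_j)/L^+L^-.\end{array} \]

For $A=\{1,\dots,r\}$ we drop the subscript. Thus $M_vf(g)$ is the continuation of $\int_{N'_v}W_f(ng)\,dn$, and
\[ \frac{m(s)}{z(s)}=\frac{\prod_iL_i(2s_i)\prod_{i<j}L_{ij}(s_i+s_j)}{\prod_{i,j}L_{ij}(s_i+s_j^\circ)}. \]
This is holomorphic at $s^\circ$. Indeed, when $b_i=1$ the function $L_i$ has a simple pole at $1$, so $L_i(2s_i)/L_i(s_i+\frac12)$ tends to $\frac12$. By (C),
\begin{equation}\label{ratio}
(m/z)(s^\circ)=2^{-r_1}\,\mathbf L_0^S(\Psi)^{-1}>0.
\end{equation}

Let $\Res$ denote the iterated residue at $s^\circ$, taken first in $s_r$, then in $s_{r-1}$, and so on. Once $s_j=s_j^\circ$, the denominator $L_{ij}(1+s_i-s_j)$ of $z$ cancels a factor of the numerator. So at the stage of $s_i$, the only numerator factors left in that variable are the $L_{ij}(1+s_i-s_j^\circ)$ with $j\le i$. Since $b_j\le b_i$, they are evaluated at points $\ge1$. Since the blocks are distinct, only $j=i$ gives a pole. Thus $z$ has exactly a simple pole at every stage, and
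\begin{equation}\label{c}
c:=\Res z\ne0.
\end{equation}

\section{Spectral decomposition}

\subsection{Singularities}
Fix a box $\varepsilon\le\Re s_i\le\varepsilon^{-1}$, with $\varepsilon>0$ small. Let $\ell$ be one of the functionals
\[ \Phi\mapsto\int_{[J]}\Phi\bar\xi,\qquad\Phi\mapsto\mathcal F_{\mf z+\mf n'}\Phi(hg), \]
and put $\mathcal E(s)=\ell(E(f,s))$, with $f$ good in the first case. We claim that
\begin{equation}\label{tame}
p_0(s)\prod_{i<j}D_{ij}(s_i-s_j)\prod_i(s_i-s_i^\circ)^{n}\cdot\mathcal E(s)
\end{equation}
is holomorphic of finite order on the box, for suitable $n$, $p_0$ and $D_{ij}$ independent of $\ell$ and $f$. Here $p_0$ and $D_{ij}$ are entire of finite order, $p_0(s^\circ)=1$, and $1/D_{ij}$ is holomorphic of finite order in closed strips of the right half-plane.

To see this, note that the rank-one operators are rational in $q_v^{-s}$ at finite places. At infinite places they have polynomial growth after multiplication by a polynomial \cite{VW}. Put into $D_{ij}(x)$ the function $L_{ij}(1+x)$, with its pole removed, and factors cancelling the local poles $s_i-s_j=x$ with $\Re x\le0$.

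Every other polar hyperplane is either $s_i=s_i^\circ$ or misses $s^\circ$. Indeed $s_i^\circ\le s_j^\circ$ for $i<j$, the local poles in $s_i+s_j$ have real part less than $1$ by (C), and $s_i^\circ+s_j^\circ=1$ forces $\tau_i\not\cong\tau_j$. The hyperplanes missing $s^\circ$ are cancelled by $p_0$. The remaining denominators have arguments of real part greater than $1$.

Let $p_{ij}(s_i)$ be $D_{ij}(s_i-s_j^\circ)$ divided by its leading term at $s_i^\circ$. For large $n'$, put
\[ p(s)=p_0(s)\prod_{i<j}p_{ij}(s_i)^{n'}\prod_i\exp\big((s_i^\circ)^{4n'}-s_i^{4n'}\big), \]
so that $p(s^\circ)=1$. Form the wave packet
\[ \Theta_f=\frac1{(2\pi i)^r}\int p(s)E(f,s)\,ds\ \in L^2([\wt G]), \]
over a contour in the cone of convergence.

A normalised Casimir operator $\Omega$ acts on these wave packets as multiplication by $q(s)=\sum n_is_i^2$. On their closed span it is self-adjoint and bounded above \cite[III.1]{MW1}. Let $\Phi_f$ be the orthogonal projection of $\Theta_f$ to the subspace on which $\Omega=q(s^\circ)$ and the Hecke algebra outside $S$ acts as on $I(s^\circ)$.

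The projection commutes with $\wt G(k_S)$. So $\Phi_f$ is a smooth vector, and hence has uniform moderate growth. It is a spherical Hecke eigenvector in a unitary representation. If non-zero, it therefore generates $\pi(\Psi_v^+\lambda_v)$ at every split $v\notin S$, and this is a product of $d$ characters.

\subsection{Key argument}

\begin{prop}\label{key}
At every stage of $\Res\mathcal E$ the pole is at most simple, and $\ell(\Phi_f)=\Res\mathcal E$.
\end{prop}

\begin{proof}
We use descending induction on the stage $i$. Fix generic $s_1,\dots,s_{i-1}$ far into the positive cone. Put $q_i(s)=\sum_{j\ge i}n_js_j^2$ and $x_0=q_i(s^\circ)$. For $t>0$, consider
\[ \mathcal I(t)=\int e^{tq_i(s)}p(s)\mathcal E(s)\prod_{j\ge i}\frac{ds_j}{2\pi\sqrt{-1}}. \]

Choose $\frac12>a_1>\cdots>a_r>\varepsilon$. Move $s_r,s_{r-1},\dots,s_i$ in turn to the lines $\Re s_j=a_j$. While $s_j$ moves, earlier variables lie to its right. A later variable $s_{j'}$ either lies on $\Re s_{j'}=a_{j'}<a_j$ or has been fixed at $s_{j'}^\circ$ by a residue. In the first case $D_{jj'}$ has no zeros. In the second case a bounded power of $D_{jj'}(s_j-s_{j'}^\circ)$ appears in the denominator, and $p_{jj'}^{n'}$ cancels it away from $s_j^\circ$. So the only pole crossed is $s_j=s_j^\circ$.

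Since $a_j<s_j^\circ$, every term in which some variable remains on its line is $o(e^{tx_0})$. Hence
\begin{equation}\label{asymp}
\mathcal I(t)=e^{tx_0}\big(\Pi(t)+o(1)\big)\qquad(t\to\infty),
\end{equation}
where the polynomial $\Pi$ comes from the full iterated residue. The poles at the stages $j>i$ are simple by induction. As $\partial q_i/\partial s_i\ne0$ at $s^\circ$, a pole of order $\nu\ge1$ at stage $i$ gives $\deg\Pi=\nu-1$.

On the other hand, the integral over $s_i,\dots,s_r$ produces a wave packet on the unitary group $\wt G_i$ with Levi factor $\prod_{j\ge i}\GL_{n_j}\times H$. The factor $e^{tq_i}$ applies to it the heat operator of the Casimir of $\wt G_i$. We obtain $\mathcal I(t)$ by then forming the Eisenstein series in $s_1,\dots,s_{i-1}$ and applying $\ell$.

By Sobolev's inequality, smooth vectors in $L^2([\wt G_i])$ have moderate growth with a fixed exponent. So this Eisenstein series converges absolutely, and the resulting functional is continuous for a Sobolev norm. Composing it with the spectral projections of the Casimir gives a finite complex measure $\mu$, with support bounded above, such that
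\[ \mathcal I(t)=\int_{\mathbb R}e^{tx}\,d\mu(x). \]
The Laplace transform of $\mathcal I$ is $\int(y-x)^{-1}d\mu(x)$. By \eqref{asymp}, it is holomorphic for $\Re y>x_0$. Stieltjes inversion shows that $\mu$ vanishes on $(x_0,\infty)$. Dominated convergence now gives $e^{-tx_0}\mathcal I(t)\to\mu(\{x_0\})$. So $\Pi$ is constant, and the pole is at most simple.

For $i=1$ we have shown that $\ell(\Theta')=\Res\mathcal E$, where $\Theta'$ is the projection of $\Theta_f$ to the $q(s^\circ)$-eigenspace of $\Omega$. Let $T$ be a Hecke operator outside $S$, with eigenvalue $\hat T(s)$ on $I(s)$. Replacing $p$ by $p\hat T$ and using the simplicity of the poles, we get
\[ \ell(T\Theta')=\hat T(s^\circ)\,\ell(\Theta'). \]
By the Stone--Weierstrass theorem, the joint spectral measure of the Hecke algebra attached to $\ell$ and $\Theta'$ is concentrated at that eigencharacter. Thus $\ell(\Phi_f)=\ell(\Theta')$.
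\end{proof}

\begin{prop}\label{flat}
For every family $f_v$, the iterated limit
\[ M_v^\circ f_v=\lim_{s_1\to s_1^\circ}\cdots\lim_{s_r\to s_r^\circ}M_vf_v \]
exists. For $g\in\wt G(k_S)$,
\[ \mathcal F_{\mf z+\mf n'}\Phi_f(\,\cdot\,g)=\frac{c}{2^{r_1}\mathbf L_0^S(\Psi)}\bigotimes_{v\in S}M_v^\circ f_v(g_v). \]
\end{prop}

\begin{proof}
Consider the summand $A$ of \eqref{CT}. If $j$ is the largest index not in $A$, the summand has no pole at stage $j$, so it disappears there. Thus only the summands with $A\supset\{i,\dots,r\}$ can have a pole at stage $i$.

For generic $s_1,\dots,s_{i-1}$, their leading coefficients transform under distinct characters of the centre of $\GL_d$, and so cannot cancel. By Proposition \ref{key} and descending induction, each has at most a simple pole.

By \eqref{ratio} and \eqref{c}, $m(s)$ has exactly a simple pole at every stage. So $\bigotimes M_vf_v$ is regular at every stage. To isolate one place, take sections at the others which are compactly supported on $N'$ and for which $M_vf_v(1)$ is entire and non-zero at $s^\circ$. The formula now follows from Proposition \ref{key}.
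\end{proof}

\section{Global period}\label{global}

\subsection{Normalised local functionals}
For a family $f$ at $v$ and $j\in J_v$, put
\[ T_f(j)=\int_{Y(k_v)}M_v^\circ f(yj)\,dy\ \in\sigma_v. \]
Each of the successive integrals converges. Indeed, by Proposition \ref{flat} it is a factor of the corresponding global integral \eqref{exchange}, and the other factors can be made non-zero because exchange is injective. For the same reason, $f\mapsto T_f$ commutes with convolution on $J_v$.

Call a good family $f$ \emph{pure} if $T_f$ belongs to the model of $\wt\omega_v\otimes\pi_v$, that is, if
\[ T_f(j)=\beta_v(j\xi_f')\qquad(j\in J_v) \]
for some $\xi_f'\in\wt\omega_v\otimes\pi_v$. This vector is unique, by irreducibility.

We show below that there are pure families with $\xi_f\ne0$, and that there is a constant $\kappa(B_v)\ne0$ with
\begin{equation}\label{kappa}
\xi_f=\kappa(B_v)\,\xi'_f\qquad\text{for all pure }f.
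\end{equation}
This characterisation of $\kappa(B_v)$ is purely local. Replacing $B_v$ by $aB_v$ multiplies $\xi_f$ by $\bar a$ and $\xi'_f$ by $a^{-1}$, so
\[ \kappa(aB_v)=|a|^2\kappa(B_v). \]
Define $B_v^\natural$ by the condition $|\kappa(B_v^\natural)|=1$. It is unique up to a scalar of modulus one. Define $l_v$ to be the composite of the normalised functionals of the successive descents.

\subsection{Proof of Theorem \ref{step}}
Let all $f_v$, $v\in S$, be good. By Propositions \ref{RS} and \ref{key}, the projection of $\Phi_f|_{[J]}$ to $\wt\omega\otimes\pi$ is
\begin{equation}\label{one}
c\,\frac{\Delta_H^S}{\Delta_G^S}\bigotimes_{v\in S}\xi_{f_v}.
\end{equation}
By Propositions \ref{DD} and \ref{flat}, for $j\in J(k_S)$,
\begin{equation}\label{twice}
\mathcal F_{\mf r}\Phi_f(\,\cdot\,j)=\frac{c}{2^{r_1}\mathbf L_0^S(\Psi)}\bigotimes_{v\in S}T_{f_v}(j_v).
\end{equation}

To compare these, we remove the other constituents of the descent of $\Phi_f$. Fix a unit vector $\phi=\otimes\phi_v\in\wt\omega$, spherical outside $S$, and a $K$-type at each $v\in S$. Lemma \ref{split}, applied to $\Psi^+\lambda$, and Proposition \ref{L2} show that this $K$-isotypic part of the component $(\Phi_f)_\phi$ lies in a finite sum of discrete representations $\pi'$ with parameter $\Psi$. By (A), these agree with $\pi$ outside $S$, and $\pi$ occurs only once.

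Choose $h_v\in C_c^\infty(G_v)$, of the given $K$-type on both sides, which acts on $\pi_v$ as the projection to that $K$-type and kills each $\pi'_v\not\cong\pi_v$. The kernel
\[ ug\longmapsto h_v(g)\overline{\langle\wt\omega(ug)\phi_v,\phi_v\rangle} \]
is rapidly decreasing modulo $\wt U^1$. After scaling, it lifts to a Schwartz function $\mathbf h_v$ on $J_v$ which acts on any $\wt\omega_v\otimes\rho$ as $\mathrm{pr}_{\phi_v}\otimes\rho(h_v)$. Put $f'_v=\mathbf h_v*f_v$.

The $\chi$-coefficient of $\Phi_{f'}$ along $\wt U^1$, restricted to $[J]$, now lies in $\wt\omega\otimes\pi$. It therefore equals \eqref{one} for $f'$. Apply $\mathcal F_{\mf r}$, compare with \eqref{twice}, and cancel $c\ne0$. We get
\begin{equation}\label{compare}
\mathcal F_{\mf r}\Big(j\bigotimes\xi_{f'_v}\Big)=C^S\bigotimes T_{f'_v}(j_v),\qquad C^S=\frac{\Delta_G^S}{2^{r_1}\Delta_H^S\,\mathbf L_0^S(\Psi)}.
\end{equation}

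By Lemma \ref{test}, we can arrange that all $\xi_{f'_v}\ne0$. The right side of \eqref{compare} lies in $\sigma$, and the translates of $\bigotimes\xi_{f'_v}$ span a dense subspace of $\bigotimes_{v\in S}\wt\omega_v\otimes\pi_v$. By \eqref{contract}, every component of $D\varphi$ lies in $\sigma$ when $\varphi$ is spherical outside $S$. As $S$ is arbitrarily large, $D$ maps $\pi$ to $\omega\otimes\sigma$.

The left side of \eqref{compare} is thus $\bigotimes\beta_v(j_v\xi_{f'_v})$. In particular, these $f'_v$ are pure.

Now let the $f_v$ be any pure families. Then \eqref{compare} says that $\bigotimes\mathbf h_v$ kills $\bigotimes\xi_{f_v}-C^S\bigotimes\xi'_{f_v}$. Since $\phi$ and the $K$-types are arbitrary,
\[ \bigotimes_{v\in S}\xi_{f_v}=C^S\bigotimes_{v\in S}\xi'_{f_v}. \]
Varying one $f_v$ at a time proves \eqref{kappa}, and shows that $\prod_{v\in S}\kappa(B_v)=C^S$.

Finally write $B_v=a_vB_v^\natural$. Then $\prod|a_v|^2=C^S$ and $D=\prod a_v\cdot\bigotimes B_v^\natural$. This is the formula of Theorem \ref{step}.\qed

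\subsection{Proof of Theorem \ref{main}}
Since $\mathcal P$ is non-zero on $\pi$, all successive descents are non-zero. By Theorem \ref{step}, each is irreducible and cuspidal, so the theorem applies again at the next step.

After $m$ steps the block sizes are $b_i-m$. Since $\lambda|_{\A^\times}=\eta^{d+1}$,
\[ L(s,\tau_i\lambda,\As^{(-1)^{N-d}})=L(s,\tau_i,\As^{(-1)^{N+1}}). \]
So the successive factors $\mathbf L_0$ multiply to $\mathbf L(\Psi)$. The factors $\Delta$ telescope to $\Delta_G$. Each block has size $1$ at exactly one step, so the powers of $2$ multiply to $2^r$.\qed

\medskip
Comparing the theorem for $S$ and $S\cup\{v\}$ shows that, at almost all $v$, a unit spherical vector satisfies $\|l_v(\varphi_v)\|^2=\Delta_{G,v}/\mathbf L_v(\Psi)$.

\section{Local relative characters}\label{local}

Let $d$ be odd. Discard finitely many places, independently of $\pi$, so that the following hold. The place $v$ is finite and unramified over $\mathbb Q$, with residue characteristic greater than $2\dim\wt V$. The character $\psi_v$ is unramified. The $c_i$, the $c_i^-$ and a lattice in $W_v$ span a self-dual lattice. The resulting lattice $\mathcal L\subset\wt{\mf g}_v$ gives the chosen measures on all the groups used above.

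\begin{prop}\label{stable}
If such a place $v$ splits in $E$, then for all $\varphi,\varphi'\in\pi_v$,
\[ \langle B_v^\natural\varphi,B_v^\natural\varphi'\rangle=\int_{U_v}^{\mathrm{st}}\langle u\varphi,\varphi'\rangle\chi(u)^{-1}du. \]
The right side is the common value of the integrals over all large compact open subgroups.
\end{prop}

There is no condition on the ramification of $\pi_v$. The proof uses Howe vectors, as does the generic case in \cite{LMM}, with the subgroups of \cite{MW3}.

\begin{proof}
Let $K_n=\exp\bigoplus_j\varpi^{n(1-2j)}\mathcal L_j$. This group is conjugate to a principal congruence subgroup, and $\chi$ is a character of it. Put $U_n=U\cap K_n$. For large $n$, the $\chi$-average of a given vector over $U_n$ is a $\chi$-eigenvector of $G\cap K_n$. Below, $\alpha_1,\alpha_2,\alpha_3$ are integers depending only on $N$ and $d$.

An element of $U_{n+1}$ normalises $G\cap K_n$. It fixes $\chi$ only if it lies in $U_n$, since $\mathrm{ad}\,e$ is injective on $\mf u$ modulo $\varpi$. So for two eigenvectors, the integrals over $U_{n+1}$ and $U_n$ agree. Averaging and repeating shows that the stable integral exists. On eigenvectors it equals
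\[ \vol(U_n)\langle\varphi,\varphi'\rangle=q_v^{n\alpha_1}\langle\varphi,\varphi'\rangle. \]
By Lemma \ref{split}, it also equals $\gamma\langle B_v\varphi,B_v\varphi'\rangle$ for a constant $\gamma$.

Take $u_0$ as in Lemma \ref{test}, and let $u_n$ be its $\chi$-average over $Z\cap K_n$. Fix $w\ne0$ in $\sigma_v$. Let $f_n$ be the $\chi$-eigenvector of $K_n$ supported on $PK_n$ with $f_n(1)=u_n\otimes w$.

We have $K_n=(P\cap K_n)(J\cap K_n)$, because $\mf p+\mf j=\wt{\mf g}$ modulo $\varpi$. Equivariance under the column groups shows that $W_{u_n}|_{\GL_l}$ is supported on $Z_l(\GL_l\cap K_n)$. So $f_n$ is elementary, and $W_{f_n}|_J$ is supported on $(R\cap P)H(J\cap K_n)$. For every eigenvector $\varphi$, it follows that
\[ \langle\xi_{f_n},\varphi\rangle=q_v^{n\alpha_2}\langle w,B_v\varphi\rangle. \]
In particular $\xi_{f_n}$ is a non-zero eigenvector for large $n$.

Next, $M_v^\circ f_n(1)=\vol(N'\cap K_n)\,w$. In each exchange, equivariance under $\mf x\cap\log K_n$ confines the variable to the dual lattice $\mf y\cap\log K_n$. Hence $T_{f_n}(1)=q_v^{n\alpha_3}w$.

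All discrete representations with parameter $\Psi$ have the same component at $v$. So no convolution at $v$ is needed to obtain \eqref{compare}, and $f_n$ is pure. Thus
\[ B_v\xi_{f_n}=\kappa(B_v)\,q_v^{n\alpha_3}w. \]
Taking $\varphi=\xi_{f_n}$ above gives $\kappa(B_v)>0$ and
\[ \|B_v\xi_{f_n}\|^2=\kappa(B_v)\,q_v^{n(\alpha_3-\alpha_2)}\|\xi_{f_n}\|^2. \]
Therefore $\gamma\,\kappa(B_v)=q_v^{n(\alpha_1+\alpha_2-\alpha_3)}$ for all large $n$. This forces $\gamma\,\kappa(B_v)=1$, so $\gamma=1$ for $B_v^\natural$.
\end{proof}

If all $d_j$ are odd, we may apply Proposition \ref{stable} at each step. It shows that $l_v(\varphi)\overline{l_v(\varphi')}$ is the iterated stable integral of the matrix coefficient over the unipotent group defining $\mathcal P$.

\end{document}
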